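\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\step}[2]{\medskip\noindent\fbox{\textsc{Step #1:}} \emph{#2}\par\smallskip}
\DeclareMathOperator{\supp}{supp}

\title[Fractional KdV equation]{Propagation of regularity for the fractional Korteweg--de Vries equation with $L^2$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the fractional Korteweg--de Vries equation
\[
\partial_tu-D_x^\alpha\partial_xu+u\partial_xu=0,\qquad x,t\in\R,\quad 0<\alpha<1 .
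\]
Mendez showed that regularity of the datum on a right half-line travels to the left with infinite speed, provided that the datum lies in $H^s(\R)$ with $s>2-\alpha/2$. For every $\alpha>1/2$ we prove this for data in $L^2(\R)$, for every real order $r\ge\alpha/2$ and for all positive times. The range of $\alpha$ is optimal. Our proof also shows that smooth solutions are global when $\alpha>1/2$, as conjectured by Klein and Saut; this was known for $\alpha>2/3$. For $\alpha\le 1/2$ we obtain a priori bounds and propagation of regularity in $H^s(\R)$, $s>1-13\alpha/8$.
\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the initial value problem (IVP) for the fractional Korteweg--de Vries (fKdV) equation
\begin{equation}\label{ivp}
\begin{cases}
\partial_tu-D_x^\alpha\partial_xu+u\partial_xu=0, & x,t\in\R,\ 0<\alpha<1,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
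where $D_x^\alpha$ has symbol $|\xi|^\alpha$. The flow conserves $\|u\|_2$ and the energy
\[
E(u)=\frac12\|D_x^{\alpha/2}u\|_2^2-\frac16\int_\R u^3\dd x .
\]
The scaling index is $\frac12-\alpha$, so the problem is $L^2$-subcritical exactly when $\alpha>\frac12$.

Isaza, Linares and Ponce discovered that one-sided regularity of the datum propagates with infinite speed for the KdV and Benjamin--Ono equations \cite{ILP1,ILP2}. Fractional orders were treated for KdV in \cite{KLPV} and for related models in \cite{FMR,GR}. Mendez proved the property for $1<\alpha<2$ in \cite{M2}, and for \eqref{ivp} he obtained the following.

\begin{thm}[\cite{M1}]\label{old}
Let $u_0\in H^s(\R)$, $s>2-\frac\alpha2$, and let $u$ be the solution of \eqref{ivp} on $[0,T]$. If $\partial_x^mu_0\in L^2((x_0,\infty))$ for an integer $m\ge2$, then for $v\ge0$, $\epsilon>0$ and $\tau>4\epsilon$,
\[
\sup_{0\le t\le T}\int_{x_0+\epsilon-vt}^\infty(\partial_x^mu)^2\dd x
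+\int_0^T\!\!\int_{x_0+\epsilon-vt}^{x_0+\tau-vt}\big(D_x^{m+\frac\alpha2}u\big)^2\dd x\dd t<\infty .
\]
\end{thm}

The same paper treats finitely many fractional orders between consecutive integers, and the corresponding terms with a Hilbert transform. Its proof needs $\partial_xu\in L^1_TL^\infty_x$, which is known for $s>\frac32-\frac{3\alpha}8$ \cite{LPS}.

The Cauchy theory goes further. Molinet, Pilod and Vento proved local well-posedness for $s>\frac32-\frac{5\alpha}4$ in \cite{MPV1}, and lowered this index for $\alpha>\frac15$ in \cite{MPV2}. There they also proved a priori bounds for $s>\widetilde s_\alpha$, where $\widetilde s_\alpha$ equals $\frac32-\frac\alpha{1-\alpha}$ on $(0,\frac12]$, $1-\alpha$ on $[\frac12,\frac23]$, and $\frac12-\frac\alpha4$ on $[\frac23,1]$. It follows that smooth solutions are global for $\alpha>\frac23$. The conjectured range, based on the computations of Klein and Saut \cite{KS}, is $\alpha>\frac12$. To our knowledge these are the best results available.

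It is natural to ask whether propagation of regularity requires any smoothness of the datum to the left of $x_0$. We show that for $\alpha>\frac12$ it does not.

By a \emph{smooth solution} we mean one in $C([0,T]:H^\infty(\R))$. By the classical energy method, each datum in $H^\infty(\R)$ has a unique smooth solution, which persists while its $H^2$ norm is bounded. For $u_0\in L^2(\R)$ let $u^n$ be the smooth solution with datum $n\varrho(n\,\cdot)*u_0$, where $0\le\varrho\in C_0^\infty((-1,1))$ and $\int\varrho=1$. We call $u$ a \emph{limit solution} on a time interval if, along a subsequence, $u^n(t)\rightharpoonup u(t)$ in $L^2(\R)$ for every $t$ in that interval. Given $x_0\in\R$, $T>0$, $v\ge0$ and $\tau>\epsilon>0$, put
\[
\mathcal N_r(u)=\sup_{0\le t\le T}\|u(t)\|_{H^r((x_0+\epsilon-vt,\infty))}^2
+\int_0^T\|u(t)\|^2_{H^{r+\frac\alpha2}((x_0+\epsilon-vt,\,x_0+\tau-vt))}\dd t .
\]

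\begin{thmx}\label{A}
Let $\frac12<\alpha<1$ and let $r\ge\frac\alpha2$ be real.
\begin{enumerate}
\item[(i)] Every smooth solution of \eqref{ivp} is global, and
\[
\sup_{0\le t\le T}\|u(t)\|_{H^r}\le c(\alpha,r,T,\|u_0\|_{H^r}).
\]
\item[(ii)] Let $u_0\in L^2(\R)\cap H^r((x_0,\infty))$. Then there are limit solutions on $[0,\infty)$. Each of them solves \eqref{ivp} in the sense of distributions and satisfies, for all $T,v,\epsilon,\tau$,
\[
\mathcal N_r(u)\le c\big(\alpha,r,T,v,\epsilon,\tau,\|u_0\|_2,\|u_0\|_{H^r((x_0,\infty))}\big).
\]
\end{enumerate}
\end{thmx}

For the full range of $\alpha$ we set
\[
s_*(\alpha)=\begin{cases}1-\frac{13\alpha}8,&0<\alpha\le\frac12,\\[2pt]
\max\{\frac{5-7\alpha}8,0\},&\frac12<\alpha<1.\end{cases}
\]

\begin{thmx}\label{B}
Let $0<\alpha<1$ and $r\ge s>s_*(\alpha)$.
\begin{enumerate}
\item[(i)] For each $R>0$ there are $T_0,C>0$ such that every smooth solution with $\|u_0\|_{H^s}\le R$ exists on $[0,T_0]$ and satisfies $\|u(t)\|_{H^s}\le C$ there.
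\item[(ii)] Let $u_0\in H^s(\R)\cap H^r((x_0,\infty))$. Let $T$ be such that, for large $n$, the $u^n$ exist on $[0,T]$ and $\|u^n\|_{L^\infty_TH^s_x}\le C_1$; by (i) there is such a $T>0$. Then there are limit solutions on $[0,T]$. Each of them solves \eqref{ivp} in the sense of distributions and satisfies
\[
\mathcal N_r(u)\le c\big(\alpha,s,r,T,v,\epsilon,\tau,C_1,\|u_0\|_{H^r((x_0,\infty))}\big).
\]
\end{enumerate}
\end{thmx}

The restriction on $\alpha$ in Theorem \ref{A} cannot be relaxed.

\begin{thmx}\label{C}
Let $0<\alpha\le\frac12$. There are $c>0$ and data $\varphi_n\in C_0^\infty((-1,0))$, all with the same $L^2$ norm, such that for each large $n$ the smooth solution with datum $\varphi_n$ either does not exist on all of $[0,1]$ or satisfies
\[
\sup_{0\le t\le1}\|u(t)\|^3_{L^3((1,\infty))}\ge c\,n^{1/2}.
\]
In particular, the statement of Theorem \ref{A} is false for these $\alpha$.
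\end{thmx}

\begin{rem}
For every $\alpha\in(0,1)$ the index $s_*(\alpha)$ is smaller than all the thresholds quoted above. In the ranges of well-posedness of \cite{LPS,MPV1,MPV2}, the $u^n$ converge in $C([0,T]:H^s)$ to the solution. So Theorem \ref{B} applies to all the solutions on the line constructed there, and it contains Theorem \ref{old}. By Theorem \ref{A}(i), those solutions are global if $\alpha>\frac12$ and $s\ge\frac\alpha2$.
\end{rem}

\begin{rem}
We do not prove that limit solutions are unique outside the known ranges of well-posedness. We do not claim that $s_*(\alpha)$, or the condition $r\ge\frac\alpha2$, is optimal.
\end{rem}

As in \cite{ILP1,M1}, regularity is gained in small steps on nested moving half-lines. The difference is that each step uses bilinear $L^2$ bounds and an $L^6$ bound in place of $\|\partial_xu\|_{L^1_TL^\infty_x}$. We obtain them by the method of corrected density--flux identities and interaction Morawetz estimates, which Ifrim and Tataru developed for cubic equations \cite{IT1,IT2,IT4}; see also \cite{PV,TZ}. The index $\frac{5-7\alpha}8$ corresponds by scaling to their lifespan $\varepsilon^{-8}$ for focusing problems with data of size $\varepsilon$ \cite{IT2}. Our corrections are local versions of the modified energies of \cite{CKSTT,MPV1,MPV2}. The main work is to carry this out for a quadratic nonlinearity with a derivative, on half-lines, and with a gain at each step. To start from $L^2$ we use a weighted energy, in the spirit of \cite{Kato,GV}.

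Sections 2 and 3 contain notation and elementary estimates. Section 4 introduces the weights and the weighted energy. Section 5 proves the inductive step, and Sections 6 and 7 prove the theorems.

\section{Notation}

We write $m(D)$ for the Fourier multiplier with symbol $m$, $\|\cdot\|_p$ for the norm of $L^p(\R)$, and $f^h=f(\cdot+h)$ for translation in $x$. The space $H^r(I)$ consists of the restrictions to $I$ of elements of $H^r(\R)$. The symbols $\lesssim$ and $\sim$ have their usual meaning. When a large frequency $N$ is under study, $X\lessapprox Y$ means $X\lesssim(\log N)^CY$.

Put $\lambda=1.01$. The frequencies $K,L,M,N,P$ range over $\{1,\lambda,\lambda^2,\dots\}$. Two frequencies are \emph{separated} if the larger is at least $\lambda^3$ times the smaller. Fix an even $\chi\in C_0^\infty([-\lambda,\lambda])$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let
\[
u_{\le N}=\chi(D/N)u,\qquad u_1=u_{\le1},\qquad u_N=u_{\le N}-u_{\le N/\lambda}\quad(N>1).
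\]
For $N>1$ and real $u$ we have $u_N=2\operatorname{Re}u_N^+$, where $u_N^+=\phi_0(D/N)u$ and $\supp\phi_0\subset[\lambda^{-1},\lambda]$. Let $J=(\lambda^{-4/3},\lambda^{4/3})$; its length is less than $0.027$. Fix real $\phi_1,\phi_2,\ldots\in C_0^\infty(J)$ with $\phi_{k+1}=1$ near $\supp\phi_k$ for $k\ge0$, and put $f_{N,k}=\phi_k(D/N)u$.

Given $T$ and $v$, for $b\in[-\infty,\infty)$ and $c\in\R$ we define
\[
\Omega_b=\{(x,t):0\le t\le T,\ x+vt>b\},\qquad \Pi_c=\Omega_c\setminus\Omega_{c+1},
\]
and $\|F\|_{L^\infty L^p(\Omega_b)}=\|\one_{\Omega_b}F\|_{L^\infty_TL^p_x}$.

\section{Inequalities \& commutators}

\begin{lem}\label{LP}
Let $I'\subset I$ be intervals such that $I'$ is at positive distance from $\R\setminus I$, or let $I'=I=\R$. For $r,n>0$,
\begin{align*}
\|f_N\|_{L^\infty(I')}&\lesssim N^{1/2}\|f_N\|_{L^2(I)}+N^{-n}\|f\|_2,\\
\|f\|_{H^r(I')}^2&\lesssim\sum_NN^{2r}\|f_N\|_{L^2(I)}^2+\|f\|_2^2,\\
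\sum_{N>1}N^{2r}\|f_N^+\|_{L^2(I')}^2&\lesssim\|f\|_{H^r(I)}^2+\|f\|_2^2 .
\end{align*}
\end{lem}

\begin{proof}
The function $f_N$ is reproduced by a Schwartz kernel at scale $1/N$. This gives the first bound. It also gives $\|wf_N\|_{H^k}\lesssim N^k\|f_N\|_{L^2(I)}+N^{-n}\|f\|_2$ for integers $k\ge0$, where $w$ is a smooth cutoff equal to $1$ on $I'$ and supported well inside $I$. The second bound follows by almost orthogonality, using $k=0$ and some $k>r$. For the third, replace $f$ by an extension of $f|_I$. The difference vanishes on $I$, so its pieces are $O(N^{-n})$ in $L^2(I')$.
\end{proof}

The next lemma is the interaction Morawetz estimate in div--curl form; compare \cite{PV,IT1,TZ}.

\begin{lem}\label{divcurl}
Let $\partial_t\rho_l=\partial_xj_l+S_l$ on $\R\times[0,T]$ for $l=1,2$, where all functions are smooth and belong to $L^\infty_T(L^1_x\cap L^\infty_x)$. Then
\[
\Big|\iint(j_1\rho_2-\rho_1j_2)\dd x\dd t\Big|\le2\prod_{l=1,2}\big(\|\rho_l\|_{L^\infty_TL^1_x}+\|S_l\|_{L^1_TL^1_x}\big).
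\]
\end{lem}

\begin{proof}
Differentiate $\iint_{y<x}\rho_1(x,t)\rho_2(y,t)\dd x\dd y$ in $t$ and integrate over $[0,T]$.
\end{proof}

\subsection{Multilinear symbols}

Let $\Lambda[m](f_1,\dots,f_k)$ be the multilinear Fourier multiplier with symbol $m(\xi_1,\dots,\xi_k)$. If $m(\xi)=\int\ex^{iy\cdot\xi}\dd\nu(y)$ for a finite measure $\nu$, then
\begin{equation}\label{kernel}
\Lambda[m](f_1,\dots,f_k)=\int f_1^{y_1}\cdots f_k^{y_k}\dd\nu(y).
\end{equation}
We always write $\Sigma$ for the sum of all the variables of a symbol, so that $\partial_x\Lambda[m]=\Lambda[i\Sigma m]$.

We say that $m\in\W_L$ if $\int(1+L|y|)^n\dd|\nu|\le C_n$ for all $n$, with $C_n$ independent of all frequency parameters. This class is stable under products and under bounded linear substitutions. We have $\W_L\subset\W_{L'}$ for $L'\le L$, and $\partial_l\W_L\subset L^{-1}\W_L$. The class contains $F(\ell_1(\xi)/L_1,\dots,\ell_d(\xi)/L_d)$ whenever $F$ is bounded in $C_0^\infty$, the $\ell_l$ are fixed linear forms and all $L_l\gtrsim L$.

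\begin{lem}\label{division}
If $m\in\W_L$ vanishes on $\{\Sigma=0\}$, then $m=i\Sigma m'$ with $m'\in L^{-1}\W_L$.
\end{lem}

\begin{proof}
Write $m(\xi)=\Sigma\int_0^1(\partial_1m)(\xi_1-t\Sigma,\xi_2,\dots,\xi_k)\dd t$.
\end{proof}

Put $\omega(\xi)=\xi|\xi|^\alpha$ and $g(\xi,\eta)=\frac{\omega(\xi)+\omega(\eta)}{\xi+\eta}$. Then
\begin{equation}\label{g}
g(\xi,\eta)=\int_0^1\omega'(t\xi-(1-t)\eta)\dd t\qquad\text{for }\xi>0>\eta .
\end{equation}
So $g$ is smooth on $\{\xi\eta\ne0\}$. It is even, symmetric and homogeneous of degree $\alpha$.

\begin{lem}\label{res}
\begin{enumerate}
\item[(a)] If $|\xi|\sim|\eta|$, then $\big|g(\xi,\eta)-|\xi+\eta|^\alpha\big|\sim|\xi|^\alpha$.
\item[(b)] Let $\Phi=\sum_{l=1}^4\omega(\xi_l)$. On $\{\Sigma=0,\ \xi_1\xi_2\xi_3\xi_4\neq0\}$,
\[
\Phi=(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_1+\xi_4)H,
\]
where $H$ is smooth, homogeneous of degree $\alpha-2$ and nowhere zero.
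\item[(c)] The sum of three or five real numbers with moduli in $[d,\lambda^4d]$ has modulus at least $0.9\,d$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The difference is continuous and homogeneous. It equals $\omega'(\xi)$ if $\xi+\eta=0$. Otherwise it is nonzero because $\omega$ is odd and strictly superadditive on $(0,\infty)$.

(b) On $\{\Sigma=0\}$ the product of the three linear factors is $\frac13\sum\xi_l^3$, so we may permute the variables. If three of them have the same sign, neither $\Phi$ nor the product vanishes. Otherwise let $\xi_1,\xi_3>0>\xi_2,\xi_4$. Then $\xi_1+\xi_3>0$ and
\[
\Phi=(\xi_1+\xi_2)(\xi_1+\xi_4)\int_0^1\!\!\int_0^1\omega''\big(\xi_1-t(\xi_1+\xi_2)-t'(\xi_1+\xi_4)\big)\dd t\dd t' .
\]
The argument of $\omega''$ is a convex combination of the $|\xi_l|$, so the integral is smooth and positive.

(c) Both $2-\lambda^4$ and $3-2\lambda^4$ exceed $0.9$.
\end{proof}

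\subsection{Commutator expansions}

Let $\M$ be a multiplier whose symbol is smooth, even, positive and equal to $|\xi|^\alpha$ for $|\xi|\ge1$. Write $D_x^\alpha\partial_x=\M\partial_x+\mathcal K$. Then $\mathcal K$ maps $L^2$ to $H^\infty$, and its kernel is $O((1+|x|)^{-2-\alpha})$.

Let $w$ be a function such that $w'$ and all its derivatives are bounded. By the standard pseudodifferential calculus, $[\M,w]$ is bounded on $L^2$ and
\begin{equation}\label{comm1}
\partial_x[\M,w]=\alpha w'\M+w''m_1(D)+\mathcal E,
\end{equation}
where $m_1\in L^\infty$ and $\mathcal E:L^2\to H^{2-\alpha}$ is bounded. By Schur's test $[\mathcal K,w]$ is bounded on $L^2$. Hence
\begin{equation}\label{comm2}
[D_x^\alpha\partial_x,w]-(1+\alpha)w'\M\quad\text{is bounded on }L^2 .
\end{equation}

\section{Weighted functions}

Extend $(1+\ex^{-\tan x})^{-2}$ from $(-\frac\pi2,\frac\pi2)$ by $0$ to the left and by $1$ to the right. For each bounded open interval $I$, an affine change of variable gives a smooth function $\zeta_I$ such that:
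\begin{enumerate}
\item $\zeta_I=0$ to the left of $I$, $\zeta_I=1$ to the right of $I$, and $\zeta_I'>0$ on $I$;
\item $\sqrt{\zeta_I}$ and $\sqrt{\zeta_I'}$ are smooth.
\end{enumerate}
In Sections 4--6 all weights are evaluated at $x+vt$.

\begin{prop}\label{ham}
Let $\frac12<\alpha<1$ and $b>0$. Let $u$ be a smooth solution on $[0,T]$ with $\|u_0\|_2+\|u_0\|_{H^{\alpha/2}((0,\infty))}\le R$. Then, with $C=C(\alpha,b,v,T,R)$,
\[
\|u_N\|_{L^\infty L^2(\Omega_b)}\le CN^{-\alpha/2},\qquad\sup_c\|u_N\|_{L^2(\Omega_b\cap\Pi_c)}\le CN^{-\alpha}.
\]
\end{prop}

\begin{proof}
We may assume $b\le1$. Let $\zeta=\zeta_I$, where $I=(b/4,b/2)$ or $I=(c,c+3)$ with $c\ge b/4$. Put $\psi=\sqrt\zeta$, $\eta=\sqrt{\zeta'}$ and $z=\M u-\frac12u^2$, so that $\partial_tu=\partial_xz+\mathcal Ku$. The weighted energy $E_\zeta=\int\zeta(\frac12u\M u-\frac16u^3)\dd x$ satisfies
\begin{multline*}
\frac{\mathrm dE_\zeta}{\mathrm dt}
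=\underbrace{v\int\eta^2\Big(\frac12u\M u-\frac16u^3\Big)}_{B_1}
\ \underbrace{-\frac12\int\eta^2z^2-\frac12\int z\,\partial_x[\M,\zeta]u}_{B_2}\\
+\underbrace{\int\Big(\zeta z+\frac12[\M,\zeta]u\Big)\mathcal Ku}_{B_3}.
\end{multline*}
Let $X=1+\|\eta\M u\|_2$. Since $\|u\|_2\le R$, we have $\|\eta u\|_{H^\alpha}\lesssim X$. By the Gagliardo--Nirenberg inequality,
\[
\|\eta u^2\|_2\lesssim\|\eta u\|_\infty\lesssim X^{\frac1{2\alpha}} .
\]
Thus $B_1=O(X)$. The function $z$ is bounded in $H^{-1}$, so $B_3$ and $\int z\,\mathcal Eu$ are $O(1)$. From \eqref{comm1} and $\zeta''=2\eta\eta'$ we get
\[
B_2=-\frac{1+\alpha}2\|\eta\M u\|_2^2+O\big(X^{1+\frac1{2\alpha}}\big).
\]
Since $\frac1{2\alpha}<1$, it follows that $\frac{\mathrm d}{\mathrm dt}E_\zeta+C^{-1}\|\eta u\|_{H^\alpha}^2\le C$.

Next, $\int\zeta u\M u=\int\psi u\,\M(\psi u)+O(1)$, and $\int\zeta|u|^3\le R\|\psi u\|_4^2\lesssim\|\psi u\|_{H^{1/4}}^2$. As $\frac14<\frac\alpha2$, interpolation gives $E_\zeta+C\sim\|\psi u\|^2_{H^{\alpha/2}}+1$. Therefore
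\[
\sup_{0\le t\le T}\|\psi u\|_{H^{\alpha/2}}^2+\int_0^T\|\eta u\|_{H^\alpha}^2\dd t\le C,
\]
uniformly in $c$. Lemma \ref{LP} finishes the proof.
\end{proof}

\section{The inductive step}

Fix $s>s_*(\alpha)$ and put
\[
\kappa=\min\{\alpha,s+\alpha-\tfrac12\}>0,\qquad\beta=\max\{2\alpha-1,0\}.
\]
If $\alpha>\frac12$ let $\theta=\sigma_0=0$. If $\alpha\le\frac12$ let $\theta=\frac12-\alpha+5\delta$ and $\sigma_0=s$. By the definition of $s_*(\alpha)$ we can fix $\delta>0$ so small that, for all $\sigma\ge\sigma_0$,
\begin{gather}
\theta\le\sigma,\qquad2\theta+\delta\le1,\qquad10\delta\le\kappa,\label{P1}\\
1-2\alpha+10\delta\le\min\{2\theta,\,2\sigma-2\theta\},\label{P2}\\
8s\ge5-7\alpha+6\theta+12\delta.\label{P3}
\end{gather}
Given $\sigma\ge\sigma_0$, define
\[
y_N=N^{\frac{\alpha-1}2-\sigma-\delta},\qquad Y_{N,M}=y_NN^\theta M^{-2\theta},\qquad Z_N=N^{\alpha-\delta}Y_{N,N}.
\]
Then $Y_{N,M}$ is nonincreasing in each index, and
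\begin{equation}\label{yY}
N^{1-\alpha}y_N^2=N^{-2\sigma-2\delta},\qquad Y_{N,N}\le y_N,\qquad Y_{N,1}Z_N\le N^\alpha y_N^2 .
\end{equation}
We say that $\mathbf H(\sigma,b)$ holds with constant $A$ if, for all $N$ and all $M\le\lambda^{-3}N$,
\begin{align}
\|u_N\|_{L^\infty L^2(\Omega_b)}&\le AN^{-\max\{s,\sigma\}},\tag{H1}\\
\sup_c\|u_N\|_{L^2(\Omega_b\cap\Pi_c)}&\le AN^{-\sigma-\frac\alpha2+\delta},\tag{H2}\\
\sup_h\big\|(\one_{\Omega_b}u_N)(\one_{\Omega_b}u_M)^h\big\|_{L^2_TL^2_x}&\le AY_{N,M},\tag{H3}\\
\|u_N\|^3_{L^6(\Omega_b)}&\le AZ_N.\tag{H4}
\end{align}

\begin{prop}\label{main}
Let $\gamma=\delta^2/5$ and $\sigma\ge\sigma_0$. Let $u$ be a smooth solution on $[0,T]$ satisfying $\mathbf H(\sigma,b)$ with constant $A$. Let $b<b'\le b+1$, or $b=b'=-\infty$, and put $b''=\frac{b+b'}2$. Then \textup{(H2)--(H4)} hold for $(\sigma+\gamma,b')$ with a constant $C$. Moreover, for $N>1$,
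\begin{multline}\label{energy}
\|u_N\|_{L^\infty L^2(\Omega_{b'})}^2+N^\alpha\sup_c\|u_N\|^2_{L^2(\Omega_{b'}\cap\Pi_c)}\\
\le C_0\|u_N^+(0)\|_{L^2((b'',\infty))}^2+CN^{-2\sigma-\delta}.
\end{multline}
The constant $C_0$ depends only on $\alpha$ and, if $b$ is finite, on $b'-b$. The constant $C$ depends also on $s,\delta,\sigma,v$ and on upper bounds for $A$, $T$ and $\|u_0\|_2$.
\end{prop}

The proof occupies the rest of this section. For bounded $N$ all claims follow from Bernstein's inequality and the conservation of $\|u\|_2$, so we take $N$ large. We use two conventions.

\smallskip
\emph{Localization.} Let $m\in\W_{N^\varepsilon}$ for a fixed $\varepsilon>0$. Let $f_1,\dots,f_k$ be $O(N^C)$ in $L^\infty_T(L^2_x\cap L^\infty_x)$; this is true of all pieces of $u$ whose frequency is at most a fixed power of $N$. Let $b_1<b_2$. The part of \eqref{kernel} with $|y|\ge b_2-b_1$ is $O(N^{-n})$, for every $n$, in $L^\infty_T(L^1_x\cap L^\infty_x)$ (with $L^2_x$ in place of $L^1_x$ if $k=1$). We drop such errors. On $\Omega_{b_2}$ the remaining part is at most
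\[
\int\prod_{l=1}^k\big|(\one_{\Omega_{b_1}}f_l)^{y_l}\big|\dd|\nu|(y).
\]
We write $F\prec[f_1,\dots,f_k]$ if $F$ has a bound of this form with a measure of mass $\lessapprox1$. The bounds (H1)--(H4) allow arbitrary translations of the factors, so they apply to such brackets through H\"older's inequality. Each use shrinks the region by an arbitrarily small amount, and only boundedly many successive uses occur. We therefore omit the intermediate regions. In this sense $f_{N,k}$ may be replaced by the $u_{N'}$ with $\lambda^{-2}N\le N'\le\lambda^2N$. By (H1) and Lemma \ref{LP}, on these regions
\begin{equation}\label{Linf}
|u_L|\lesssim L^{\frac12-s}\le L^{\alpha-\kappa}.
\end{equation}

\emph{Very high frequencies.} Consider terms with symbol in $N^C\W_{N^\delta}$ that contain two factors $u_K,u_{K'}$ with $K\sim K'\gtrsim N^{C'}$, the other factors being $O(N^C)$ in $L^\infty$. Their sum over $K,K'$ has $L^1$ norm $O(N^{C''}(N^{-2sC'}+N^{-n}))$, with $C''$ independent of $C'$. Here we use (H1) for the main part of \eqref{kernel} and $\sum_K\|u_K\|_2^2\lesssim1$ for the tail. Since $s>0$, this is $O(N^{-2\sigma-1})$ when $C'$ is large.

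\smallskip
The core of the argument is a corrected conservation law. Call $a$ \emph{$k$-admissible} if it is the symmetrization of a smooth function supported in $\supp\phi_k\times(-\supp\phi_k)$. Put
\[
a_N=a(\cdot/N),\qquad\rho_2=\Lambda[a_N](u,u),\qquad j_2=\Lambda[ga_N](u,u),\qquad f=f_{N,k+1}.
\]
We use four types of majorants $\mathfrak m$, each with a \emph{top frequency} $K$, where $N\lesssim K\le N^C$:
\begin{itemize}
\item[(0)] $[f,f]$, with $K=N$;
\item[(I)] $N^{-\alpha}[f,f,u_L]$, with $L\le N/2$ and $K=N$;
\item[(II)] $K^{-\alpha}[u_{K_1},u_{K_2},u_{K_3}]$, with $K_1\sim K_2\sim K$ and $K_3\sim N$, the largest and the smallest of the $K_l$ being separated;
\item[(III)] $K^{-2\alpha}[u_{K_1},u_{K_2},u_{K_3},u_{K_4}]$, with all $K_l\sim K$.
\end{itemize}
Clearly $\rho_2\prec[f,f]$ and $j_2\prec N^\alpha[f,f]$.

\begin{lem}\label{flux}
Assume $\mathbf H(\sigma,b)$ and let $a$ be $k$-admissible. There are $\rho,j,S$ such that
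\[
\partial_t\rho=\partial_xj+S,\qquad\|S\|_{L^1(\Omega_{b_1})}\lessapprox N^{-2\sigma-2\delta}
\]
for $b_1>b$ (or $b_1=b=-\infty$). The differences $\rho-\rho_2$ and $j-j_2$ are sums of $\lessapprox1$ terms. Each term of the first is $\prec\mathfrak m$ and each term of the second is $\prec K^\alpha\mathfrak m$, for some $\mathfrak m$ of type \textup{I}, \textup{II} or \textup{III} with top frequency $K$.
\end{lem}

Steps 1 and 2 prove this lemma. The construction is linear in $a$ and uses finitely many derivatives of $a$, so the constants are bounded by a fixed $C^l$ norm of $a$.

\step{1}{Cubic corrections.}

By the equation and the symmetry of $a$,
\[
\partial_t\rho_2=\partial_xj_2-\Lambda[a_N](\partial_xu^2,u).
\]
Let $c_0$ be a small power of $\lambda$, depending on $k$ and $\alpha$, and let $N_*$ be a frequency comparable to a large power of $N$. Put $U=u_{\le c_0N}$ and $V=u_{\le N_*}-U$. In the identity $u^2=2Uu-U^2+(u-U)^2$ the term $U^2$ does not contribute. Replacing $(u-U)^2$ by $V^2$ produces only very high frequency terms, which we put into $S$.

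For a symbol $m(\xi_1,\xi_2)$ define $\mathcal Rm(\xi_1,\xi_2,\mu)$ by
\begin{equation}\label{R}
(\xi_1+\mu)m(\xi_1+\mu,\xi_2)+(\xi_2+\mu)m(\xi_1,\xi_2+\mu)=(\xi_1+\xi_2+\mu)m+\mu\,\mathcal Rm .
\end{equation}
By Taylor's formula, $\mathcal Ra_N$ is a fixed smooth function of $(\xi_1,\xi_2,\mu)/N$. Identity \eqref{R} gives
\[
2\Lambda[a_N](\partial_x(Uu),u)=\partial_x(U\rho_2)+\Lambda[i\mu\,\mathcal Ra_N](u,u,U).
\]
Let $\ell(\mu)=|\mu|^\alpha(1-\chi(\mu/N^\delta))$ and define
\begin{gather*}
p=-\frac{\mathcal Ra_N(\xi_1,\xi_2,\mu)}{g(\xi_1,\xi_2)-\ell(\mu)}\,\chi\Big(\frac\mu{2c_0N}\Big),\qquad
\widetilde p=\frac{a_N(\xi_1+\xi_2,\xi_3)}{g(\xi_1,\xi_2)-|\xi_1+\xi_2|^\alpha},\\
\rho_3=\Lambda[p](u,u,U)+\Lambda[\widetilde p\,](V,V,u),\\
j_3=-U\rho_2+\Lambda[g(\xi_1,\xi_2)p](u,u,U)+\Lambda[g(\xi_1+\xi_2,\xi_3)\widetilde p\,](V,V,u).
\end{gather*}
The denominator of $p$ is $\sim N^\alpha$. In the term with $\widetilde p$ we have $|\xi_1|\sim|\xi_2|\gtrsim N$, so Lemma \ref{res}(a) controls its denominator. We have the identities
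\begin{align*}
\omega(\xi_1)+\omega(\xi_2)+\omega(\mu)&=\Sigma\,g(\xi_1,\xi_2)-\mu\big(g(\xi_1,\xi_2)-|\mu|^\alpha\big),\\
\omega(\xi_1)+\omega(\xi_2)+\omega(\xi_3)&=\Sigma\,g(\xi_1+\xi_2,\xi_3)+(\xi_1+\xi_2)\big(g(\xi_1,\xi_2)-|\xi_1+\xi_2|^\alpha\big).
\end{align*}
Write $\rho_3=\Lambda[q](u,u,u)$ with $q$ symmetric. Apart from the terms already put into $S$, we obtain
\[
\partial_t(\rho_2+\rho_3)=\partial_x(j_2+j_3)+S_3+S_4,
\]
where
\[
S_3=\Lambda[p]\big(u,u,D_x^\alpha\partial_x\chi(D/N^\delta)u\big),\qquad S_4=-\tfrac32\Lambda[q](u,u,\partial_xu^2).
\]

The symbol $q$ has the following properties.
\begin{itemize}
\item[(q1)] On its support $|\Sigma|\le0.03N$, all $|\xi_l|\lesssim N_*$, and some $|\xi_l|$ lies in $NJ$. In particular the two largest moduli are comparable.
\item[(q2)] In a region $|\xi_3|\lesssim|\xi_1|\sim|\xi_2|\sim K$, the symbol vanishes unless $|\xi_3|\lesssim N\lesssim K$. In the coordinates $(\xi_1,\Sigma,\xi_3)$ it satisfies
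\[
|\partial_{\xi_1}^{n_1}\partial_\Sigma^{n_2}\partial_{\xi_3}^{n_3}q|\lesssim K^{-\alpha-n_1}N^{-n_2}(|\xi_3|+N^\delta)^{-n_3}.
\]
\item[(q3)] $q(-\xi)=q(\xi)$ on $\{\Sigma=0\}$.
\end{itemize}
Properties (q1) and (q2) are read off from the formulas. Indeed, if $K\gg N$ only $\widetilde p$ contributes; if $|\xi_3|\ll N$ only $p$ contributes, with $\mu=\xi_3$; and in the remaining case every term is smooth at scale $N$. For (q3), note that $a^\circ(\xi)=a_N(\xi,-\xi)$ is even. On $\{\Sigma=0\}$ the numerator of $\widetilde p$ is $a^\circ(\xi_3)$, and $\mu\mathcal Ra_N=-\xi_1a^\circ(\xi_1)-\xi_2a^\circ(\xi_2)$. All the other ingredients are even.

By (q2), $q$ is a sum of $\lessapprox1$ symbols in $K^{-\alpha}\W_{N^\delta}$, where $K$ is the largest frequency of the piece. Likewise $p$ is a sum of $\lessapprox1$ symbols in $N^{-\alpha}\W_{N^\delta}$. For small $c_0$, the first two arguments of $\Lambda[p]$ see only $f$ and $\overline f$. Hence the terms of $\rho_3$ and $j_3$ that contain $U$ are of type I. Those that contain $V$ are of type II, the separation being a consequence of $|\Sigma|\le0.03N$ and Lemma \ref{res}(c). The last argument of $S_3$ is $O(N^{3\delta})$ in $L^\infty$. So $\|S_3\|_{L^1}\lessapprox N^{3\delta-\alpha-2\sigma}$, which is acceptable by \eqref{P1}.

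\step{2}{The quartic source.}

Decompose $S_4$ into the terms $-\frac32\Lambda[q](u_{K_1},u_{K_2},\partial_x(u_{K_3}u_{K_4}))$, and put those of very high frequency into $S$. There remain $\lessapprox1$ terms. Let $K_1^*\ge\dots\ge K_4^*$ be the ordered frequencies. By (q1), a nonzero term has input frequencies $\xi_l$ with
\begin{equation}\label{small}
\max|\xi_l|\ge0.49N,\qquad|\Sigma|\le\tfrac1{16}\max|\xi_l|.
\end{equation}
Thus $K_1^*\sim K_2^*\gtrsim N$. Fix a power $c_1$ of $\lambda$ with $c_1\le c_0/10$. We distinguish three classes.

\smallskip
\S.1 \emph{The terms with $K_3^*\le c_1N$.} Only $p$ contributes to them. With $W=u_{\le c_1N}$, their sum is
\[
-\Lambda[p](u,u,W\partial_xW)-2\Lambda[p](\partial_x(Wu),u,W).
\]
Apply \eqref{R} to the first two variables of $p$, placing the new variable last. The second term becomes
\[
-\partial_x\big(W\Lambda[p](u,u,W)\big)+W\Lambda[p](u,u,\partial_xW)-\Lambda[\mathcal Rp](u,u,W,\partial_xW).
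\]
We add $-W\Lambda[p](u,u,W)$ to the flux; it is of type I because $|W|\lessapprox N^\alpha$. In all the other terms the derivative falls on a low frequency. They are therefore majorized by sums of
\[
N^{-\alpha}(L+N^\delta)[u_{N'},u_{N''},u_L,u_{L'}],\qquad N'\sim N''\sim N,\quad L,L'\le c_1N .
\]
By (H3), \eqref{P1} and \eqref{yY}, each has $L^1$ norm
\[
\lessapprox N^{-\alpha}(L+N^\delta)\,y_N^2N^{2\theta}L^{-2\theta}\lesssim N^{1-\alpha}y_N^2=N^{-2\sigma-2\delta}.
\]

\S.2 \emph{The terms with $K_3^*>c_1N$ and $K_4^*<K_1^*/10$.} We claim that both pairs $(K_1^*,K_3^*)$ and $(K_2^*,K_4^*)$ are separated. If not, three of the $|\xi_l|$ lie in an interval $[d,\lambda^4d]$. The sum of these three frequencies has modulus in $[0.9d,3.2d]$. By \eqref{small} the fourth modulus lies in $[0.8d,3.5d]$, which contradicts $K_4^*<K_1^*/10$.

Let $P=K_1^*$. The symbol is a sum of $\lessapprox1$ elements of $P^{1-\alpha}\W_{N^\delta}$. By (H3) and $\theta\le\sigma$, the $L^1$ norm is
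\[
\lessapprox P^{1-\alpha}Y_{P,N}Y_{P,1}=P^{2\theta-2\sigma-2\delta}N^{-2\theta}\lesssim N^{-2\sigma-2\delta}.
\]

\S.3 \emph{The terms with $K_4^*\ge K/10$, where $K=K_1^*$.} We remove these with a quartic correction. Put $\mu=\xi_1+\xi_2$ and $\mu'=\xi_3+\xi_4$. Let $L_0$ be the first frequency above $N^\delta$. Write $1=\sum_{L\ge L_0}\chi_L$, where $\chi_{L_0}=\chi(\cdot/L_0)$ and $\chi_L=\chi(\cdot/L)-\chi(\lambda\cdot/L)$ for $L>L_0$. Let $\Theta=\prod_l\vartheta(\xi_l/K)$, where $\vartheta\in C_0^\infty(\R\setminus\{0\})$ is even and equals $1$ on $[\frac1{20},2]$.

This class of quadruples is invariant under the exchange $(K_1,K_2)\leftrightarrow(K_3,K_4)$. So its total contribution is the sum, over the class and over $L$, of $\Lambda[m_L](u_{K_1},\dots,u_{K_4})$, where
\[
m_L=-\frac{3i}4\big(\mu'\chi_L(\mu')q(\xi_1,\xi_2,\mu')+\mu\chi_L(\mu)q(\xi_3,\xi_4,\mu)\big)\Theta .
\]
By (q2), only $L\lesssim N\lesssim K$ occurs, and $m_L\in LK^{-\alpha}\W_L$.

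We now restrict to $\{\Sigma=0\}$. Put $z=(\xi_1-\xi_2)/K$ and $z'=(\xi_3-\xi_4)/K$. By (q2), on the support of $\Theta$ we can write
\[
\chi_L(\mu)q(\xi_1,\xi_2,-\mu)=K^{-\alpha}F(\mu/L,z),
\]
with $F$ bounded in $C_0^\infty$. Since $q$ is symmetric, we can take $F$ even in $z$. By (q3), $q(\xi_3,\xi_4,\mu)=q(-\xi_3,-\xi_4,-\mu)$. Hence
\[
m_L=\frac{3i}4K^{-\alpha}\mu\,\big(F(\mu/L,z)-F(\mu/L,z')\big)\Theta .
\]
The difference vanishes when $z=z'$ and when $z=-z'$. By Taylor's formula it equals $(z^2-z'^2)F_1(\mu/L,z,z')$, where $F_1$ and its derivatives are bounded and $F_1=0$ unless $|\mu|\lesssim L$. Also $z^2-z'^2=4K^{-2}(\xi_1+\xi_3)(\xi_1+\xi_4)$. Lemma \ref{res}(b) now gives
\[
m_L=i\Phi e_L\quad\text{on }\{\Sigma=0\},\qquad e_L=3K^{-\alpha-2}F_1\Theta/H .
\]

Regard $e_L$ as a function of $(\xi_1,\xi_2,\xi_3)$, and extend it to $\R^4$ by multiplying by $\chi(\Sigma/(c_2L))$. We take the constant $c_2$ so small that, on the support, $|\Sigma|\le K/100$ and all $|\xi_l|\sim K$. Then $e_L\in K^{-2\alpha}\W_L$. On the support $|\mu|+|\mu'|\lesssim L$, and $\Phi=\mu g(\xi_1,\xi_2)+\mu'g(\xi_3,\xi_4)$. Hence $\Phi e_L\in LK^{-\alpha}\W_L$. By Lemma \ref{division},
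\[
m_L-i\Phi e_L=i\Sigma e_L',\qquad e_L'\in K^{-\alpha}\W_L .
\]
We add $-\Lambda[e_L](u_{K_1},\dots,u_{K_4})$ to the density and $\Lambda[e_L'](u_{K_1},\dots,u_{K_4})$ to the flux. These terms are of type III, and they cancel the quartic terms of this class.

In exchange, the nonlinear part of the time derivative of the new density gives quintic sources. Those of very high frequency go into $S$. Up to relabelling, the others are majorized by
\[
K^{1-2\alpha}[u_M,u_{M'},u_{K_2},u_{K_3},u_{K_4}],\qquad M\ge M',\quad M\gtrsim K .
\]
If $M\ge100K$, then $M'\sim M$ and both are separated from all the $K_l$. We use (H3) twice and \eqref{Linf} once. The $L^1$ norm is $\lessapprox K^{1-\alpha}Y_{M,K}^2\le K^{1-\alpha}y_K^2$.

If $M<100K$, the largest and the smallest of the five frequencies are separated, by Lemma \ref{res}(c) and $|\Sigma|\le K/100$. The other three are $\sim K$. By (H3), (H4) and \eqref{yY}, the $L^1$ norm is $\lessapprox K^{1-2\alpha}Y_{K,1}Z_K\le K^{1-\alpha}y_K^2$.

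In both cases the bound is $K^{-2\sigma-2\delta}\lesssim N^{-2\sigma-2\delta}$. This proves Lemma \ref{flux}.

\step{3}{The weighted energy estimate.}

In a majorant of type I, II or III, estimate all factors except the first two by \eqref{Linf}. Since $\beta\le\min\{\alpha,2\kappa\}$, the majorant reduces to
\begin{equation}\label{reduce}
N^{-\kappa}(N/K)^\beta[u_{K_1},u_{K_2}],\qquad K_1\sim K_2\sim K .
\end{equation}
Let $\zeta=\zeta_I$ with $\inf I>b$. If $b=-\infty$ we also allow $\zeta\equiv1$. Then
\begin{equation}\label{wflux}
\partial_t(\zeta\rho)=\partial_x(\zeta j)+S_\zeta,\qquad S_\zeta=\zeta S+\zeta'(v\rho-j).
\end{equation}
By \eqref{P2} we have $2\sigma+\beta\ge2\delta$. So \eqref{reduce}, (H1) and (H2) give
\begin{gather}
\|\zeta(\rho-\rho_2)\|_{L^\infty_TL^1_x}+\|\zeta'(j-j_2)\|_{L^1}+\|\zeta'\rho\|_{L^1}\lessapprox N^{-2\sigma-\kappa+2\delta},\label{err}\\
\|\zeta\rho\|_{L^\infty_TL^1_x}+\|S_\zeta\|_{L^1}\lessapprox N^{-2\sigma+2\delta}.\label{mass}
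\end{gather}
These bounds are uniform when $I$ is translated to the right.

Take for $a$ the symmetrization of $\phi_0(\xi_1)\phi_0(-\xi_2)$, so that $\rho_2=|u_N^+|^2$. On $\{\xi_1+\xi_2=0\}$ we have $g=(1+\alpha)|\xi_1\xi_2|^{\alpha/2}$. By Lemma \ref{division},
\[
j_2=(1+\alpha)|D_x^{\alpha/2}u_N^+|^2+\partial_xj_2',\qquad j_2'\prec N^{\alpha-1}[u_N,u_N].
\]
By (H2), $\|\zeta''j_2'\|_{L^1}\lessapprox N^{-1-2\sigma+2\delta}$. We integrate \eqref{wflux} and use \eqref{err} and Lemma \ref{flux}. This gives
\[
\sup_t\int\zeta|u_N^+|^2\dd x+\iint\zeta'|D_x^{\alpha/2}u_N^+|^2\dd x\dd t
\le2\int\zeta|u_N^+|^2\dd x\Big|_{t=0}+CN^{-2\sigma-\delta}.
\]
For the first term of \eqref{energy} take $I=(b'',b')$, or $\zeta\equiv1$ if $b=-\infty$. For the second take $I=(c,c+3)$ with $c\ge b''$, and note that $N^{\alpha/2}u_N^+$ is obtained from $D_x^{\alpha/2}u_N^+$ by a multiplier in $\W_N$. This proves \eqref{energy}. By (H1) its right side is $O(N^{-2\sigma})$. Hence (H2) holds for $(\sigma+\gamma,b')$.

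\step{4}{Interaction of two densities.}

Let $N^{\delta/2}\le M\le N$ and $h\in\R$. Apply Lemma \ref{flux} at frequency $N$ to a symbol $a$, and at frequency $M$ to a symbol $\widetilde a$. The objects at frequency $M$ carry a tilde. Errors that are $O(M^{-n})$ for all $n$ are still negligible. We claim that
\begin{equation}\label{inter}
N^{-\alpha}\Big|\iint\zeta\zeta^h\big(j_2\widetilde\rho_2^{\,h}-\rho_2\widetilde j_2^{\,h}\big)\dd x\dd t\Big|\lessapprox M^{-\delta}Y_{N,M}^2+\mathcal I .
\end{equation}
Here $\mathcal I$ is the largest of the integrals $\iint\zeta\zeta^h\,\mathfrak m\,\widetilde{\mathfrak m}^h$ in which one majorant is of type I and the other is of type 0 or I.

For the full densities and fluxes, Lemma \ref{divcurl} and \eqref{mass} bound the left side, up to logarithms, by
\[
N^{-\alpha-2\sigma+4\delta}M^{-2\sigma}=Y_{N,M}^2\,N^{1-2\alpha-2\theta+6\delta}M^{4\theta-2\sigma}\le N^{-4\delta}Y_{N,M}^2 .
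\]
It suffices to check the last inequality at $M=1$ and $M=N$, where it is \eqref{P2}.

It remains to estimate $P^\alpha\iint\zeta\zeta^h\,\mathfrak m\,\widetilde{\mathfrak m}^h$, where the majorants are not both of type 0, their top frequencies are $K\gtrsim N$ and $\widetilde K\gtrsim M$, and $P=\max\{K,\widetilde K\}$. Products of types 0 and I give $N^\alpha\mathcal I$. So assume that one majorant is of type II or III. Since $\theta\le\sigma$,
\begin{equation}\label{PY}
(N/P)^\beta P^\alpha Y_{P,M}^2\lesssim N^\alpha Y_{N,M}^2 .
\end{equation}

Suppose first that one of $K,\widetilde K$ is much larger than the other. Reduce both majorants to their first two factors. By \eqref{reduce} this gains $M^{-\kappa}(N/P)^\beta$. Now pair each factor of $\mathfrak m$ with a factor of $\widetilde{\mathfrak m}$ and use (H3). The result is $\lessapprox M^{-\kappa}(N/P)^\beta P^\alpha Y_{P,M}^2$.

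Suppose next that $K\sim\widetilde K\sim P$. Keep one majorant of type II or III whole, and reduce the other to its first two factors. The reduction gives a factor $\lesssim(N/P)^\beta$; for type 0 this holds because then $P\sim N$. If the majorant kept is of type II, use (H3) for its separated pair and (H4) for the other three factors. If it is of type III, use (H4) for all six factors. The result is
\[
\lessapprox(N/P)^\beta\big(Y_{P,M}Z_P+P^{-\alpha}Z_P^2\big)\lesssim P^{-\delta}(N/P)^\beta P^\alpha Y_{P,M}^2 .
\]
In view of \eqref{PY}, this proves \eqref{inter}.

We use \eqref{inter} in the following form. Let
\[
\Theta_k(\xi)=\phi_k(\xi_1)\phi_k(-\xi_2)\phi_k(\xi_3)\phi_k(-\xi_4),\qquad
G=g(\xi_1,\xi_2)-(M/N)^\alpha g(\xi_3,\xi_4).
\]
If $m$ is bounded in $C_0^\infty$ and supported in $\supp\Theta_k$, then
\begin{equation}\label{inter2}
\Big|\iint\zeta\zeta^h\Lambda\Big[(mG)\Big(\frac{\xi_1}N,\frac{\xi_2}N,\frac{\xi_3}M,\frac{\xi_4}M\Big)\Big](u,u,u^h,u^h)\dd x\dd t\Big|\lessapprox M^{-\delta}Y_{N,M}^2+\mathcal I .
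\end{equation}
Now $\mathcal I$ is formed with $f_{N,k+2}$ and $f_{M,k+2}$, and is a supremum over all translations of the localized factors. To see this, expand $m=\sum_{n\in\mathbb Z^4}\widehat m_n\ex^{in\cdot\xi}\Theta_{k+1}$ in a Fourier series. Each term is a function of $(\xi_1,\xi_2)$ times a function of $(\xi_3,\xi_4)$, and their symmetrizations are $(k+1)$-admissible. The constants in \eqref{inter} grow polynomially in $n$, while $\widehat m_n$ decays rapidly.

\step{5}{The bilinear estimate.}

Let $M\le\lambda^{-3}N$. Suppose first that $M<N^{\delta/2}$. By the Sobolev embedding, the equation and the conservation of $\|u\|_2$,
\[
\Big(\sum_{c\in\mathbb Z}\|u_M^h\|_{L^\infty(\Pi_c)}^2\Big)^{1/2}\lesssim\|u_M(0)\|_{H^1}+\|\partial_tu_M\|_{L^1_TH^1_x}\lesssim M^3 .
\]
By (H2) and \eqref{P2}, the left side of (H3) is then
\[
\lesssim N^{-\sigma-\frac\alpha2+\delta}M^3\le N^{-3\delta}M^4Y_{N,M}\le N^{-\delta}Y_{N,M}.
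\]

Now let $M\ge N^{\delta/2}$. Choose weights $\zeta_k$ as in Step 3, with $\zeta_0=1$ on $[b',\infty)$ and $\zeta_{k+1}=1$ near $\supp\zeta_k$. If $b=-\infty$ take $\zeta_k\equiv1$. Put
\[
Q_k=\sup_h\iint\zeta_k\zeta_k^h\,|f_{N,k}|^2\,|f_{M,k}^h|^2\dd x\dd t .
\]
By \eqref{g}, $G\ge(1+\alpha)(\lambda^{-4\alpha/3}-\lambda^{-5\alpha/3})>0$ on $\supp\Theta_k$. So we may take $m=\Theta_k/G$ in \eqref{inter2}. In $\mathcal I$ we estimate the factors $u_L$ by \eqref{Linf} and use the Cauchy--Schwarz inequality. This gives
\[
Q_k\lessapprox M^{-\delta}Y_{N,M}^2+M^{-\kappa}Q_{k+2}.
\]
Bernstein's inequality gives $Q_k\lesssim N$ for each $k$, and $M^{-\kappa}\le N^{-\kappa\delta/2}$. After a number of iterations independent of $N$ we obtain $Q_0\lessapprox N^{-\delta^2/2}Y_{N,M}^2$. Since $2\gamma<\delta^2/2$, (H3) holds for $(\sigma+\gamma,b')$.

\step{6}{The $L^6$ estimate.}

Take $M=N$, $h=0$ and $\zeta=\zeta_0$. By \eqref{g}, near $\supp\Theta_0$,
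\[
G=\int_0^1\big(\omega'(t\xi_1-(1-t)\xi_2)-\omega'((1-t)\xi_3-t\xi_4)\big)\dd t .
\]
The two arguments are positive and differ by $\xi_1+\xi_4-(1-t)\Sigma$. Hence $G=(\xi_1+\xi_4)G_1+\Sigma G_2$, with $G_1,G_2$ smooth and $G_1>0$. It follows that
\[
-(\xi_1+\xi_4)(\xi_2+\xi_3)\Theta_0=mG+i\Sigma m',
\]
with $m,m'$ smooth and supported in $\supp\Theta_0$. Evaluated at $\xi/N$, the left side is a symbol of $N^{-2}(\partial_x|u_N^+|^2)^2$.

We apply \eqref{inter2} to $mG$. By (H3), (H4), \eqref{Linf} and \eqref{yY}, we have $\mathcal I\lessapprox N^{-\alpha}Y_{N,1}Z_N\le y_N^2$. In the term $i\Sigma m'$ we integrate by parts, and the derivative falls on $\zeta^2$. On the support of $\zeta'$, (H2) and \eqref{Linf} bound the integral of four factors of frequency $\sim N$ by
\[
N^{2\alpha-2\kappa}N^{-2\sigma-\alpha+2\delta}\le Ny_N^2 .
\]
This term carries a factor $N^{-1}$, so it contributes $\lessapprox y_N^2$. The same bound controls $\|\zeta'|u_N^+|^2\|_{L^2}^2$. For $F=\zeta|u_N^+|^2$ we conclude that
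\[
\|\partial_xF\|_{L^2_TL^2_x}\lessapprox Ny_N .
\]

Let $\bar s=\max\{s,\sigma\}$. We use the inequality $\|F\|_3^3\lesssim\|F\|_1^{5/3}\|\partial_xF\|_2^{4/3}$, (H1) and H\"older's inequality in $t$. They give
\[
\|u_N\|_{L^6(\Omega_{b'})}^6\lessapprox N^{-10\bar s/3}(Ny_N)^{4/3}
=Z_N^2\,N^{\frac13(5-7\alpha+6\theta+8\delta-10\bar s+2\sigma)}\le N^{-4\delta/3}Z_N^2 .
\]
The last step uses $10\bar s-2\sigma\ge8s$ and \eqref{P3}. Thus (H4) holds for $(\sigma+\gamma,b')$, and Proposition \ref{main} is proved. \qed

\section{Proof of Theorems \ref{A} and \ref{B}}

By translation invariance we take $x_0=0$. In Steps 1--3 the solution $u$ is smooth.

\step{1}{Induction on the regularity.}

Let $r\ge s$ and $\sigma_0\le\sigma\le r$. Suppose that $\mathbf H(\sigma,b)$ holds for some $b>0$. By Lemma \ref{LP}, for $b''>b$,
\begin{equation}\label{data}
\sum_{N>1}N^{2r}\|u_N^+(0)\|_{L^2((b'',\infty))}^2\lesssim\|u_0\|_{H^r((0,\infty))}^2+\|u_0\|_2^2 .
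\end{equation}
Let $\sigma'=\min\{\sigma+\gamma,r\}$. Since $2\gamma\le\delta$, \eqref{energy} and \eqref{data} give (H1) for $(\sigma',b')$. So Proposition \ref{main} yields $\mathbf H(\sigma',b')$ for every $b'>b$. The gain $\gamma$ does not depend on $\sigma$. After finitely many steps we reach $\mathbf H(r,b')$ for every $b'>b$.

Now apply \eqref{energy} with $\sigma=r$, multiply by $N^{2r}$ and sum. For every $b'>b$,
\[
\sum_NN^{2r}\Big(\|u_N\|^2_{L^\infty L^2(\Omega_{b'})}+N^\alpha\sup_c\|u_N\|^2_{L^2(\Omega_{b'}\cap\Pi_c)}\Big)\le C .
\]
If $b<\epsilon$, Lemma \ref{LP} gives $\mathcal N_r(u)\le C$. The constant depends on $u$ only through $\|u_0\|_2$, $\|u_0\|_{H^r((0,\infty))}$ and the constant in $\mathbf H(\sigma,b)$.

The same argument applies with $b=-\infty$. It bounds $\|u\|_{L^\infty_TH^r_x}$ in terms of $\|u_0\|_{H^r}$ and the constant in $\mathbf H(\sigma,-\infty)$.

\step{2}{Starting the induction in Theorem \ref{B}.}

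Take $\sigma=s$, $b=-\infty$ and $v=0$. Let $\|u_0\|_{H^s}\le R$, and let $T^*$ be the lifespan of $u$. For $T<\min\{1,T^*\}$ let $A(T)$ be the best constant in $\mathbf H(s,-\infty)$ on $[0,T]$. Since $u$ is smooth, $A(T)$ is finite and continuous, and $A(0+)\le\lambda^sR$.

Put $A_0=1+(1+C_0)\lambda^sR$ and suppose that $A(T)\le2A_0$. By Proposition \ref{main} there is $N_0=N_0(R)$ such that (H1)--(H4) hold with constant $A_0$ for $N\ge N_0$. For $N<N_0$, the equation and Bernstein's inequality give
\[
\|u_N(t)\|_2\le\|u_N(0)\|_2+CTN_0^{3/2}R^2,
\]
and the left sides of (H2)--(H4) are at most $C(N_0,R)T^{1/2}$. Hence $A(T)\le A_0$ if $T\le T_0$, for some $T_0=T_0(R)<1$. By continuity, $A(T)\le A_0$ whenever $T\le T_0$ and $T<T^*$.

Step 1 with $r=\max\{s,2\}$ bounds the $H^2$ norm uniformly on these intervals. Therefore $T^*>T_0$. Step 1 with $r=s$ then gives Theorem \ref{B}(i).

If $\|u\|_{L^\infty_TH^s_x}\le C_1$, we cover $[0,T]$ by intervals of length $T_0(C_1)$ and obtain $\mathbf H(s,-\infty)$ on $[0,T]$. This remains true for any $v$, since a moving strip is covered by boundedly many fixed ones. In particular $\mathbf H(s,\epsilon/2)$ holds. By Step 1, smooth solutions satisfy the estimate of Theorem \ref{B}(ii).

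\step{3}{Starting the induction in Theorem \ref{A}.}

Let $\alpha>\frac12$ and $s=\frac\alpha2$; then $s>s_*(\alpha)$. We have
\[
\|u\|_3^3\lesssim\|u\|_2^{3-1/\alpha}\|D_x^{\alpha/2}u\|_2^{1/\alpha},\qquad 1/\alpha<2 .
\]
So the conservation laws bound $\|u(t)\|_{H^s}$ uniformly in time. By Theorem \ref{B}(i) the solution is global. Steps 2 and 1 bound its $H^r$ norm. This proves Theorem \ref{A}(i).

For part (ii) we may use only $\|u_0\|_2$ and $\|u_0\|_{H^r((0,\infty))}$. Take $\sigma=0$ and $b=\epsilon/2$, and recall that $\theta=0$. Proposition \ref{ham} gives (H1) and (H2) on $[0,T]$. Applied with $b/2$, together with Lemma \ref{LP}, it also gives $|u_M|\lesssim M^{(1-\alpha)/2}$ on $\Omega_b$.

We prove (H3) and (H4) by a continuity argument. Proposition \ref{main} with $b'=b+1$ loses the strip $\Pi_b$, so we first estimate that strip directly. If either factor in (H3) is restricted to $\Pi_b$, the product is supported in a single strip. By Proposition \ref{ham} and \eqref{P2}, its $L^2$ norm is
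\begin{equation}\label{edge3}
\lesssim N^{-\alpha}N^{\frac{1-\alpha}2}=N^{1-2\alpha+\delta}Y_{N,M}\le N^{-\delta}Y_{N,M}.
\end{equation}
In the same way,
\begin{equation}\label{edge4}
\|u_N\|_{L^6(\Pi_b)}^3\lesssim N^{-\alpha}N^{1-\alpha}\le N^{-\delta}Z_N .
\end{equation}

Let $[t_0,t_0+T']\subset[0,T]$, and suppose that (H3) and (H4) hold on this time interval with constant $2$. Apply Proposition \ref{main} on it with $b'=b+1$, and add \eqref{edge3} and \eqref{edge4}. We find that (H3) and (H4) hold on all of $\Omega_b$, over this interval, with the factor $CN^{-\gamma}$ in place of $2$. This factor is at most $1$ for $N\ge N_0$. For $N<N_0$, Bernstein's inequality gives the constant $1$ if $T'\le T_1$. Here $N_0$ and $T_1>0$ depend only on the parameters and on the two permitted norms of $u_0$.

By continuity in $T'$, (H3) and (H4) hold with constant $1$ on every subinterval of length at most $T_1$. Summing over such subintervals gives $\mathbf H(0,b)$ on $[0,T]$. By Step 1, smooth solutions satisfy the estimate of Theorem \ref{A}(ii).

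\step{4}{Passage to the limit.}

Mollification does not increase the norms of $u_0$ in $L^2(\R)$ or $H^s(\R)$. For $n>2/\epsilon$, the norm of $u^n(0)$ in $H^r((\epsilon/2,\infty))$ is at most $\|u_0\|_{H^r((0,\infty))}$. So the preceding steps, with $x_0$ and $\epsilon$ both replaced by $\epsilon/2$, bound $\mathcal N_r(u^n)$ uniformly in $n$.

The $u^n$ are bounded in $L^\infty_TL^2_x$, and the $\partial_tu^n$ are bounded in $L^\infty_TH^{-2}_x$. The Arzel\`a--Ascoli theorem and a diagonal argument show that limit solutions exist. Each of them inherits the bound on $\mathcal N_r$, by weak lower semicontinuity and Fatou's lemma.

Finally, $v$ is arbitrary, so for each $t>0$ the sequence $u^n(t)$ is bounded in $H^r_{\mathrm{loc}}(\R)$. Along the subsequence it therefore converges strongly in $L^2_{\mathrm{loc}}(\R)$. By dominated convergence $(u^n)^2\to u^2$ in $L^1_{\mathrm{loc}}$ of space-time. Hence $u$ solves \eqref{ivp}. \qed

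\section{Proof of Theorem \ref{C}}

Let $\varphi$ be a large multiple of a nonzero, nonnegative function in $C_0^\infty((-1,0))$, so that $E(\varphi)<0$. Put $\varphi_n(x)=n^{1/2}\varphi(nx)$. Since $\alpha\le\frac12$,
\[
\|\varphi_n\|_2=\|\varphi\|_2,\qquad E(\varphi_n)\le n^{1/2}E(\varphi).
\]
Suppose that the smooth solution $u$ with datum $\varphi_n$ exists on $[0,1]$. Then $xu\in L^\infty([0,1]:L^2)$. This follows from \eqref{comm2} and Gronwall's inequality for $\|wu\|_2$, where $w$ runs over bounded smooth truncations of $x$. Hence, for $w$ as in Section 3.2,
\[
\frac{\mathrm d}{\mathrm dt}\int wu^2\dd x=-\int u\,[D_x^\alpha\partial_x,w]u\dd x+\frac23\int w'u^3\dd x .
\]

For $w=x$ the commutator is $(1+\alpha)D_x^\alpha$, and we get the virial identity
\[
\frac{\mathrm d}{\mathrm dt}\int xu^2\dd x=-4E(\varphi_n)+(1-\alpha)\|D_x^{\alpha/2}u\|_2^2\ge4n^{1/2}|E(\varphi)| .
\]
Next take $w(x)=\int_{-\infty}^x\zeta_{(1,2)}$. Since $\M$ is positive and $[\M,\sqrt{w'}]$ is bounded, \eqref{comm2} gives
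\[
\frac{\mathrm d}{\mathrm dt}\int wu^2\dd x\le C\|\varphi\|_2^2+\|u(t)\|_{L^3((1,\infty))}^3 .
\]
We have $x\le w(x)+2$, $\int w\varphi_n^2=0$ and $\int x\varphi_n^2\ge-\|\varphi\|_2^2$. Integrating both inequalities over $[0,1]$, we obtain
\[
4n^{1/2}|E(\varphi)|\le C\|\varphi\|_2^2+\sup_{0\le t\le1}\|u(t)\|_{L^3((1,\infty))}^3 .
\]
This proves the first assertion. The data vanish on $(0,\infty)$, and $H^r((1,\infty))\subset L^3((1,\infty))$ for $r\ge\frac16$. So parts (i) and (ii) of Theorem \ref{A} cannot both hold. \qed

\end{document}
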